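\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\fa{\mathfrak a}
\def\cK{\mathscr K}
\def\cV{\mathscr V}
\def\cJ{\mathscr J}
\def\cF{\mathscr F}
\def\cW{\mathscr W}
\def\Ht{\mathcal H}
\def\CV{\mathrm{CV}}
\def\PM{\mathrm{PM}}
\def\bn{\bar n}
\def\inp#1#2{\langle #1\,,\,#2\rangle}

\title{Convolution operators and pseudomeasures for semisimple groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a real semisimple algebraic group of any real rank. For all exponents $p$ outside a finite set of rational numbers, we show that every bounded operator on $L^p(G)$ commuting with right translations is a strong limit of convolution operators with compactly supported kernels and no larger norm. In particular, $\CV_p(G)=\PM_p(G)$ for these $p$. The proof inverts the Harish-Chandra transforms of a convolution kernel along all faces of the Weyl chamber.
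\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This article is concerned with the approximation of convolution operators on $L^p$ by operators with compactly supported kernels. We study this problem for real semisimple groups of any real rank, by means of Harish-Chandra transforms.

Let $G$ be a locally compact group, let $1<p<\infty$, and let $\lambda$ be the left regular representation on $L^p(G)$. The bounded operators on $L^p(G)$ that commute with right translations form the algebra $\CV_p(G)$ of convolution operators. It contains the algebra $\PM_p(G)$ of pseudomeasures, which is the weak$^*$ closure of $\lambda(L^1(G))$. For $p=2$, the commutation theorem for the group von Neumann algebra asserts that
\begin{equation}\label{e: Herz}
\CV_p(G)=\PM_p(G).\tag{I.1}
\end{equation}
Herz \cite{Herz2} established (\ref{e: Herz}) for amenable groups and all $p$. The problem of deciding which other groups satisfy it goes back to that work. It amounts to asking whether the Fig\`a-Talamanca--Herz algebra $A_p(G)$ is the natural predual of $\CV_p(G)$, see \cite{Cowling2}.

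Cowling \cite{Cowling1} treated certain simple groups of real rank one, and indicated in \cite{Cowling2} an argument for weakly amenable groups. Daws and Spronk \cite{DS} proved (\ref{e: Herz}) for groups with the approximation property, and Vergara \cite{Vergara} for groups with the $p$-approximation property. The last three arguments cut off the kernel by Herz--Schur multipliers that tend to $1$. For a simple group of real rank at least two no such multipliers exist, see \cite{LS}, \cite{HL} and \cite[Thm.\ 1.5]{Vergara}. We have found no proof of (\ref{e: Herz}) in the literature for any such group and any $p\neq2$.

Let now $G$ be the group of real points of a connected semisimple algebraic group. In Definition \ref{d: regular} we introduce the notion of a \emph{regular} exponent for $G$. All exponents are regular, except for finitely many rational ones. In Theorem \ref{t: main} we prove, for regular $p$, that
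\begin{equation}\label{e: Kaplansky}
\{T\in\CV_p(G):\|T\|\le1\}=\overline{\{\lambda(\varphi):\varphi\in C_c^\infty(G),\ \|\lambda(\varphi)\|\le1\}},\tag{I.2}
\end{equation}
with closure in the strong operator topology. This analogue of Kaplansky's density theorem implies (\ref{e: Herz}). In particular, if $p$ is irrational, then (\ref{e: Herz}) holds for every $G$ in our class. For $\mathrm{SL}(n,\R)$ it suffices that $|2/p-1|$ is not a fraction with denominator at most $2n-2$. The finitely many remaining exponents are not settled here, see Remark \ref{r: singular}.

Our method shares some steps with the work of van den Ban and Kuit \cite{BK} on cuspidal integrals. They control a Radon transform by dominating with a $K$-invariant function. They then express the Fourier transform of the associated Harish-Chandra transform through a $C$-function and move the contour, so that the obstruction appears in the singularities that are met. We take similar steps for the kernel $f$ of a convolution operator. For $p<2$ and a parabolic subgroup $P$, the contour is moved towards $(2/p-1)\rho_P+i\fa_P^*$. Regularity of $p$ ensures that the inverse $C$-function has no singularity there.

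The reason for doing so is the following. The kernel $f(xy^{-1})$ can be damped by a function of the Iwasawa projections of $x$ and $y$, with a small parameter $s>0$. This does not increase the norm, but it destroys the invariance. Damping by a function of the Cartan projection of $xy^{-1}$ keeps the invariance and gives a pseudomeasure, but its effect on the norm is not evident. After smoothing, the two operators differ by at most $s$ times certain Euclidean multiplier norms of the radial part of $f$. A priori these norms may grow like $s^{-r}$, where $r$ is the real rank. The main step, Theorem \ref{t: growth}, shows that they grow more slowly than any power of $1/s$.

The paper is organized as follows. Section \ref{s: notation} fixes notation. In Section \ref{s: kernels} we introduce a class of $K$-finite kernels and attach to every face of the Weyl chamber an exponent that measures the growth just mentioned. In Section \ref{s: HC} we show that Harish-Chandra transforms of these kernels give Euclidean $L^p$-multipliers. Section \ref{s: intertwining} contains the required estimate for intertwining operators. In Section \ref{s: inversion} we invert the transforms. The error terms belong to smaller faces, and this leads to an inequality which forces all the exponents to vanish. The two dampings are compared in Section \ref{s: approximation}.

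Several ideas are borrowed. Majorization by spherical functions and transference through an amenable subgroup are due to Herz \cite{Herz1}, \cite{Herz2}. For spherical multipliers, the passage to Euclidean multipliers on the boundary of a tube appears in the work of Anker \cite{Anker} and Ionescu \cite{Ionescu}. The expansion in \S\ref{ss: wall} is a quantitative form of Langlands' limit formula for induced matrix coefficients.

\section{Notation and preliminaries}\label{s: notation}

\subsection{Structure theory}

Throughout, $G$ is the group of real points of a connected semisimple algebraic group over $\R$, of real rank $r\ge1$. Until \S\ref{ss: main} we assume that $1<p<2$. A prime on an exponent denotes its conjugate. Positive constants that arise only from normalizations of Haar measures are suppressed.

We fix a maximal compact subgroup $K$ and a minimal parabolic subgroup $P_0=M_0AN_0$ in standard position. Let $\Sigma^+$ be the positive roots of $\fa$, with multiplicities $m_\beta$ and half sum $\rho$, and let $\Delta$ be the simple roots. The coordinates $x_\alpha=\alpha(X)$, $\alpha\in\Delta$, identify $\fa$ with $\R^\Delta$ and the closed chamber $\fa^+$ with $[0,\infty)^\Delta$. We put $t_\alpha=e^{-x_\alpha}$, so that $t^\beta:=e^{-\beta(X)}$ is a monomial in $t$ for $\beta\in\Sigma^+$. For $J\subseteq\Delta$ we write $x_J=(x_\alpha)_{\alpha\in J}$ and $|x_J|=\sum_{\alpha\in J}|x_\alpha|$.

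For $X\in\fa^+$ and $k_1,k_2\in K$ we put $\delta(k_1e^Xk_2)=\delta(X)=e^{2\rho(X)}$. Then
\begin{equation}\label{e: Cartan}
dg=j(t)\,\delta(X)\,dk_1\,dX\,dk_2,\qquad j(t)=\prod_{\beta\in\Sigma^+}(1-t^{2\beta})^{m_\beta}.
\end{equation}
We define $H(g)\in\fa$ by $g\in Ke^{H(g)}N_0$, and put $b(g)=2\rho(H(g))$.

A subset $I\subseteq\Delta$ determines a standard parabolic subgroup $P=MA_PN$, where $\fa_P$ is the common kernel of the roots in $I$. We put $L=MA_P$ and $K_M=K\cap M$, and write $\Sigma(N)$ for the roots of $\fa$ in the Lie algebra of $N$. Let $\fa^M$ be the orthocomplement of $\fa_P$. We decompose $\rho=\rho_M+\rho_P$ and $\delta=\delta_M\delta_P$ accordingly. Then $\delta_M(X)$ depends only on $x_I$, and $\delta_P$ extends to a character of $L$ that is trivial on $M$. The Haar measure of $L$ is $j_M\delta_M\,dk_1\,dX\,dk_2$, where $k_i\in K_M$, $x_I\ge0$, and $j_M$ is obtained from $j$ by setting $t_\alpha=0$ for $\alpha\notin I$. We put
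$$
L^+=K_M\exp(\fa^+)K_M .
$$
Finally, we fix $c_0>0$ such that $\delta_M(X)\le e^{c_0|x_I|}$ for all $I$ and $X$.

We will use the following parametrix, see \cite{DL}. Let $H$ be one of the groups $M$, $L$, and let $\ell\in\mathbb N$. There exist a left invariant differential operator $D$ on $H$ and $\varphi_1,\varphi_2\in C_c^\ell(H)$ such that
\begin{equation}\label{e: parametrix}
F=(DF)*\varphi_1+F*\varphi_2\qquad(F\in C^\infty(H)).
\end{equation}

\subsection{The group $\bar N_0$}

A bar denotes the image under the Cartan involution. For $t\in[0,1]^\Delta$, let $c_t$ be the endomorphism of $\bar N_0$ which acts by $t^\beta$ on the root space of $-\beta$. If $t_\alpha=e^{-x_\alpha}$, this is conjugation by $e^X$. Put $\langle\bn\rangle=2+|\log\bn|$. Since $c_t\bn$ is polynomial in $t$ and $\log\bn$, there is a constant $c$, depending only on $G$, such that
\begin{equation}\label{e: Z}
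|Z_\alpha|\le C\langle\bn\rangle^c,\qquad Z_\alpha:=(\partial_{t_\alpha}c_t\bn)(c_t\bn)^{-1}.
\end{equation}
We recall from \cite[Ch.\ IV, \S6]{Helgason} that $\Lambda(H(\bn))\ge0$ for dominant $\Lambda\in\fa^*$, that
\begin{equation}\label{e: bt}
0\le b_t(\bn)\le b(\bn),\qquad b_t(\bn):=b(\bn)-b(c_t\bn),
\end{equation}
and that $e^{-ab}$ is integrable over $\bar N_0$ for $a>1/2$. The function $e^{2b}$ is a proper polynomial on $\bar N_0$, so $\langle\bn\rangle\le Ce^{Cb(\bn)}$. Hence for every $a>1/2$ there is $\varepsilon>0$ with
\begin{equation}\label{e: moment}
\int_{\bar N_0}e^{-ab(\bn)}\langle\bn\rangle^\varepsilon\,d\bn<\infty .
\end{equation}
Also, $|H(c_t\bn)|\le C\log\langle\bn\rangle$.

\begin{Lemma}\label{l: expansion}
Let $\Delta'\subseteq\Delta$, and let $W$ be a $C^1$ function on $[0,1]^{\Delta'}$ with values in a Banach space. Assume that $\|W\|\le B$ and $\|\partial_{t_\alpha}W\|\le RB$ for all $\alpha\in\Delta'$, where $R\ge1$. Then $W=\sum_{J\subseteq\Delta'}W_J$, where $W_\emptyset=W(0)$, the function $W_J$ depends only on $x_J$, and
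$$
\|W_J\|\le2^rBR^{\varepsilon}e^{-\varepsilon|x_J|/r}\qquad(0<\varepsilon\le1).
$$
\end{Lemma}

\begin{proof}
Let $E_\alpha$ be the substitution $t_\alpha=0$, and put $W_J=\prod_{\alpha\in J}(1-E_\alpha)\prod_{\alpha\in\Delta'\setminus J}E_\alpha W$. Then $\|W_J\|\le2^rB$, and $\|W_J\|\le2^rRBt_\alpha$ for each $\alpha\in J$. Choose $\alpha\in J$ with $x_\alpha$ maximal and take a geometric mean.
\end{proof}

\subsection{Convolution operators on Euclidean spaces}

For a measure $h$ on a Euclidean space of dimension at most $r$, let $\|h\|_{\CV}$ be the norm of convolution by $h$ on $L^p$. If $w$ is the Fourier transform of $h$, we write $\|w\|_{M_p}=\|h\|_{\CV}$. We will use the following standard facts.
\begin{enumerate}
\item[(E1)] The norm is unchanged by translating $h$, by regarding a measure on a subspace as a measure on the whole space, and by letting $h$ act on functions with values in an $L^p$-space.
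\item[(E2)] Multiplying $h$ by the Fourier transform of a finite measure multiplies the norm by at most the total variation of that measure.
\item[(E3)] The norm of a finite measure does not increase under push-forward by a linear surjection. This is de Leeuw's restriction theorem \cite{deLeeuw}.
\item[(E4)] Put $|w|_\ell=\max_{|\gamma|\le r}\sup_\nu(1+|\nu|)^\ell|\partial^\gamma w(\nu)|$. Then $\|w\|_{M_p}\le\|h\|_1\le C|w|_r$.
\end{enumerate}

\section{Kernels of convolution operators}\label{s: kernels}

\subsection{Domination by a $K$-invariant function}

Let $\cK$ be the linear span of the functions $\varphi_1*T\varphi_2$, where $T\in\CV_p(G)$ and $\varphi_1,\varphi_2\in C_c^\infty(G)$ are $K$-finite on both sides. Convolution by such a function is the operator $\lambda(\varphi_1)T\lambda(\varphi_2)$. Thus every $f\in\cK$ is smooth, lies in $L^p(G)$, and defines an operator $T_f\in\CV_p(G)$.

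The space $\cK$ is stable under left and right derivatives, and under the translations
$$
f^{k_1,k_2}(g)=f(k_1gk_2)\qquad(k_1,k_2\in K).
$$
The translates of a given $f$ form a bounded subset of a finite dimensional subspace of $\cK$. There is a real valued finite linear combination $\chi$ of characters of $K$ with $\chi*f=f*\chi=f$.

\begin{Lemma}\label{l: domination}
If $f\in\cK$, then $|f|\le C\delta^{-1/p}$.
\end{Lemma}

\begin{proof}
It suffices to estimate $f(e^X)$ for $X\in\fa^+$. Let $X_0=(1,\dots,1)$ and $h(g)=f(ge^{-X_0})$. All two-sided derivatives of $h$ lie in $L^p(G)$. The derivatives of $h(k_1e^Yk_2)$ along $K\times\fa\times K$ are combinations of these with bounded coefficients. On the cube $X+X_0+[0,1]^\Delta$ the density in (\ref{e: Cartan}) is at least a constant times $\delta(X)$. Sobolev's inequality on the product of this cube with $K\times K$ gives $|h(e^{X+X_0})|\le C\delta(X)^{-1/p}$.
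\end{proof}

\subsection{Slices}

For $f\in\cK$ and $0<s\le1$ we define an integrable function on $\fa$ by
$$
f_s(X)=\delta(X)^{1/p-s}f(e^X)\quad(X\in\fa^+),\qquad f_s(X)=0\quad(X\notin\fa^+).
$$
For $J\subseteq\Delta$ and $x\in[0,\infty)^J$, we freeze the coordinates in $J$ and put
$$
S_s(f,J,x)=\sup_{k_1,k_2\in K}\big\|(f^{k_1,k_2})_s(x,\,\cdot\,)\big\|_{\CV}.
$$
The norm is taken on $\R^{\Delta\setminus J}$. For $J=\Delta$ it is the absolute value. Lemma \ref{l: domination} gives
\begin{equation}\label{e: crude}
S_s(f,\Delta,x)\le C,\qquad S_s(f,\emptyset)\le Cs^{-r}.
\end{equation}

\begin{Lemma}\label{l: restriction}
For every $f\in\cK$ there are a finite set $\cF\subset\cK$ and $C>0$ such that
$$
S_s(f,J,x)\le C\sum_{f'\in\cF}S_s(f',\emptyset)\qquad\text{for all }s,\ J,\ x.
$$
\end{Lemma}

\begin{proof}
Let $h_0\in C_c^\infty(-1,1)$ equal $1$ near $0$, and put $h_1(y)=\max(y,0)h_0(y)$. Then $h_1''$ is the sum of the Dirac measure at $0$ and a function $h_2\in C_c^\infty(0,1)$. For smooth $F$ on $\R$ we obtain
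$$
F(a)=\int h_1(y-a)F''(y)\,dy-\int h_2(y-a)F(y)\,dy.
$$
Both $h_1$ and $h_2$ are Fourier transforms of integrable functions, and they vanish for $y<0$.

We apply this to $(f^{k_1,k_2})_s$ in a variable $x_\alpha$, with $a\ge0$. The second derivative in $x_\alpha>0$ is a combination, with bounded coefficients, of functions $(f'^{\,k_1,k_2})_s$, where $f'$ runs through finitely many right derivatives of $f$. By (E2) and (E3), the slice with $x_\alpha$ frozen is therefore bounded by slices of these $f'$ in which $x_\alpha$ is free. The lemma follows by repeating this for all $\alpha\in J$.
\end{proof}

\begin{Defi}
For $J\subseteq\Delta$, let $\theta_J$ be the infimum of the numbers $\theta\ge0$ with the following property. For every $f\in\cK$ there is $C>0$ such that
$$
S_s(f,J,x)\le Cs^{-\theta}e^{c_0|x|}\qquad\text{for all $x\in[0,\infty)^J$ and all small $s>0$.}
$$
\end{Defi}

By (\ref{e: crude}) and Lemma \ref{l: restriction}, we have $\theta_\Delta=0$ and $\theta_J\le\theta_\emptyset\le r$. Moreover, for every $f\in\cK$ and $\varepsilon>0$,
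\begin{equation}\label{e: uniform}
\sup_{J,x}S_s(f,J,x)\le Cs^{-\theta_\emptyset-\varepsilon}.
\end{equation}

\section{Harish-Chandra transforms}\label{s: HC}

\subsection{Induced representations}

We fix $q_1\in(p,2)$ so close to $p$ that
\begin{equation}\label{e: Lambda2}
\Lambda_2:=\tfrac2{q'}\rho_P+\tfrac2{q_1'}\rho_M=\tfrac2{q'}\rho+2\big(\tfrac1q-\tfrac1{q_1}\big)\rho_M
\end{equation}
is dominant for all standard $P$ and all $q\in[p,q_1]$. We also fix $0<s_0<1/p-1/q_1$. From now on,
$$
0<s\le s_0,\qquad \frac1q=\frac1p-s.
$$
In Sections \ref{s: HC}--\ref{s: inversion}, $I$ is a proper subset of $\Delta$ and $P=MA_PN$ is the associated parabolic subgroup.

By a \emph{series} of $M$ we mean a family $\sigma_\mu=\mathrm{Ind}_{P'}^M(\sigma_0\otimes e^{i\mu})$, with $\mu$ real. Here $P'=M'A'N'$ is a standard parabolic subgroup of $M$ and $\sigma_0$ belongs to the discrete series of $M'$. We use the compact picture, in which the Hilbert space $V_\sigma$ and the action of $K_M$ do not depend on $\mu$. For $\nu\in\fa_P^*$ we define the representation $\sigma=\sigma_{\mu,\nu}$ of $L$ by
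$$
\sigma(me^Y)=e^{i\nu(Y)}\sigma_\mu(m).
$$
Constants $C$ may depend on the kernel, on the series and on fixed vectors. They never depend on $s$, $\mu$, $\nu$ or the variables in $G$ and $\fa$.

Let $\Xi_M$ be Harish-Chandra's basic spherical function of $M$, extended to $L$ trivially on $A_P$. By \cite{CHH}, for $\xi,\xi'$ in a fixed finite dimensional $K_M$-stable subspace of $V_\sigma$,
\begin{equation}\label{e: CHH}
|\inp{\sigma(l)\xi}{\xi'}|\le C\,\Xi_M(l)\|\xi\|\|\xi'\|.
\end{equation}
We recall that $\Xi_M\in L^{p'}(M)$, as $p'>2$.

Let $\cV$ be the space of $K$-finite functions $u:K\to V_\sigma$ with $u(km)=\sigma(m)^{-1}u(k)$ for $m\in K_M$. We extend $u\in\cV$ to $G$ in two ways:
$$
u_+(kln)=\delta_P(l)^{-1/q}\sigma(l)^{-1}u(k),\qquad u_-(kln)=\delta_P(l)^{-1/q'}\sigma(l)^{-1}u(k).
$$
Let $\pi=\pi_{s,\mu,\nu}$ be the action of $G$ on the functions $u_+$ by left translation. It is the representation induced from $\sigma_\mu$ with parameter $(2/q-1)\rho_P+i\nu$. Its matrix coefficients are $\inp{\pi(g)u}{v}=\int_K\inp{u_+(g^{-1}k)}{v(k)}\,dk$. We write this as an integral over $\bar N$ and substitute $c_t\bn$ for $\bn$. For $X\in\fa^+$ this gives
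\begin{equation}\label{e: coefficient}
\inp{\pi(k_1e^Xk_2)u}{v}=\delta_P(X)^{-1/q'}\int_{\bar N}\inp{\sigma(e^X)u_+(k_2^{-1}\bn)}{v_-(k_1c_t\bn)}\,d\bn .
\end{equation}

\begin{Lemma}\label{l: majorant}
There are a function $\omega\ge0$ on $\bar N$ and $\varepsilon>0$, depending only on $P$ and $q_1$, such that $\omega(\bn)\langle\bn\rangle^\varepsilon$ is integrable and the following holds. For $u,v\in\cV$, $X\in\fa^+$, $k_i\in K$ and $\bn_i\in\bar N$,
$$
|\inp{\sigma(e^X)u_+(k_1\bn_1)}{v_-(k_2\bn_2)}|\le C\,\delta_M(X)^{-1/q_1'}\,\omega(\bn_1).
$$
\end{Lemma}

\begin{proof}
Write $\bn_i\in Km_ie^{Y_i}N$, and let $a$ be the component of $e^X$ in $\exp\fa^M$. By (\ref{e: CHH}), the left-hand side is at most
$$
C\,\delta_P(Y_1)^{-1/q}\,\delta_P(Y_2)^{-1/q'}\,\Xi_M(m_2am_1^{-1}).
$$
The function $\Xi_M$ is dominated by the spherical function $\phi$ of $M$ with real parameter $(2/q_1-1)\rho_M$. Put $\bar N_M=\bar N_0\cap M$. Writing $\phi$ as a matrix coefficient, as in (\ref{e: coefficient}), we find
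$$
\phi(m_2am_1^{-1})=\delta_M(X)^{-1/q_1'}\int_{\bar N_M}e^{-\frac2{q_1}\rho_M(H(m_1\bn))}\,e^{-\frac2{q_1'}\rho_M(H(m_2a\bn a^{-1}))}\,d\bn .
$$
We have $H(\bn_im)=H(m_im)+Y_i$ for $m\in M$. The left-hand side in the lemma is therefore at most
$$
C\,\delta_M(X)^{-1/q_1'}\int_{\bar N_M}e^{-\Lambda_1(H(\bn_1\bn))}\,e^{-\Lambda_2(H(\bn_2a\bn a^{-1}))}\,d\bn,
$$
where $\Lambda_1=\frac2q\rho_P+\frac2{q_1}\rho_M$ and $\Lambda_2$ is given by (\ref{e: Lambda2}). Both $\Lambda_2$ and $\Lambda_1-\frac2{q_1}\rho$ are dominant. We may thus take
$$
\omega(\bn_1)=\int_{\bar N_M}e^{-b(\bn_1\bn)/q_1}\,d\bn.
$$
The integrability follows from (\ref{e: moment}), since $\bar N_0=\bar N\bar N_M$ and $\langle\bn_1\rangle\le C\langle\bn_1\bn\rangle^C$.
\end{proof}

It follows that $|\inp{\pi(g)u}{v}|\le C\delta(g)^{-1/q'}$. By Lemma \ref{l: domination} and (\ref{e: Cartan}), the integral defining $\inp{\pi(f)u}{v}$ for $f\in\cK$ is dominated by $C\int_{\fa^+}\delta^{-s}\,dX$, which is finite.

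\subsection{Transference}

We normalize the Harish-Chandra transform by
$$
\Ht_Pf(l)=\delta_P(l)^{-1/p'}\int_Nf(nl)\,dn\qquad(l\in L).
$$
Substitute $g=k_1nlk_2^{-1}$ in $\int_K\int_Gf(g)\inp{u_+(g^{-1}k_1)}{v(k_1)}\,dg\,dk_1$. This gives
\begin{equation}\label{e: Fourier HC}
\inp{\pi(f)u}{v}=\int_{K\times K}\int_L\Ht_P(f^{k_1,k_2^{-1}})(l)\,\delta_P(l)^{-s}\inp{\sigma(l)u(k_2)}{v(k_1)}\,dl\,dk_1\,dk_2 .
\end{equation}
To justify the computation, we first carry it out with $\delta^{-1/p}$ in place of $f$. We take the spherical series with $\mu=\nu=0$ and a $K$-fixed vector $u=v$. All integrands are then positive, and we obtain
\begin{equation}\label{e: HC converges}
\int_L\Ht_P(\delta^{-1/p})\,\delta_P^{-s}\,\Xi_M\,dl<\infty\qquad(0<s\le s_0).
\end{equation}
The functions $\delta$ and $\Xi_M$ change by a bounded factor under translation by elements of a compact set. Hence, by Lemma \ref{l: domination}, the integral for $\Ht_Pf$ converges absolutely and is locally bounded. By (\ref{e: CHH}), the identity (\ref{e: Fourier HC}) holds with absolutely convergent integrals.

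\begin{Lemma}\label{l: transference}
If $f\in\cK$, then convolution by $\Ht_Pf$ is bounded on $L^p(L)$.
\end{Lemma}

\begin{proof}
Let $\varphi_1,\varphi_2\in C_c(L)$, and let $\Omega\subset N$ be compact. We equip $P$ with the measure $\delta_P(l)\,dl\,dn$, so that multiplication $K\times P\to G$ carries the product measure to Haar measure. Let $u_1$ and $u_2$ be the densities on $G$ of the images of the measures with densities
$$
\chi(k)\delta_P(l)^{-1/p'}\varphi_1(l)1_\Omega(n)\quad\text{and}\quad\chi(k)\delta_P(l)^{-1/p}\varphi_2(l)1_\Omega(n).
$$
Then $\|u_1\|_{p'}\|u_2\|_p\le C|\Omega|\,\|\varphi_1\|_{p'}\|\varphi_2\|_p$. Since $\chi*f*\chi=f$, the integral $\int_Gu_1\,T_fu_2$ equals
$$
\int_{L\times L}\varphi_1(l_1)\varphi_2(l_2)\,\delta_P(l_1)^{1/p}\delta_P(l_2)^{1/p'}\int_Nf(l_1nl_2^{-1})\,|\Omega\cap n\Omega|\,dn\,dl_1\,dl_2 .
$$
Divide by $|\Omega|$ and let $\Omega$ run through a F\o lner sequence of $N$. By dominated convergence the limit is $\int\varphi_1(l_1)\varphi_2(l_2)\Ht_Pf(l_1l_2^{-1})\,dl_1\,dl_2$.
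\end{proof}

\begin{Prop}\label{p: multiplier}
For $f\in\cK$ and $u,v\in\cV$, we have $\big\|\nu\mapsto\inp{\pi_{s,\mu,\nu}(f)u}{v}\big\|_{M_p}\le C$.
\end{Prop}

\begin{proof}
By (\ref{e: Fourier HC}) and (\ref{e: CHH}), it suffices to bound $\|\delta_P^{-s}h\|_{\CV}$ uniformly, where
$$
h(Y)=\int_M\Ht_Pf(me^Y)\,\psi(m)\,dm\qquad(Y\in\fa_P)
$$
and $\psi$ is any continuous function with $|\psi|\le\Xi_M$.

We apply (\ref{e: parametrix}) on $M$ to the functions $m\mapsto f(gm)$. This gives $f=f_1*\varphi_1+f_2*\varphi_2$, with $f_i\in\cK$ and $\varphi_i\in C_c(M)$. For $\zeta,\zeta'\in C_c(\fa_P)$ it follows that
$$
\int_{\fa_P}(h*\zeta)\,\zeta'=\sum_{i=1}^2\int_L\big(\Ht_Pf_i*(\varphi_i\otimes\zeta)\big)\,(\psi\otimes\zeta').
$$
Since $\Xi_M\in L^{p'}(M)$, Lemma \ref{l: transference} yields $\|h\|_{\CV}\le C$.

It remains to shift the contour. With $y=2\rho_P(Y)$ we have $\delta_P^{-s}=e^{-s|y|}+R_s$, where $0\le R_s\le\delta_P^{-s_0}$. The first term is the Fourier transform of a probability measure, so (E2) applies to it. For the second, $\|R_sh\|_1\le C$ by (\ref{e: HC converges}).
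\end{proof}

\section{Intertwining operators}\label{s: intertwining}

The standard intertwining operator for $\pi_{s,\mu,\nu}$ is the $K$-equivariant endomorphism $\cJ=\cJ_{s,\mu,\nu}$ of $\cV$ given by
$$
\cJ u(k)=\int_{\bar N}u_+(k\bn)\,d\bn .
$$
The integral converges weakly against smooth vectors, because $\sigma_\mu$ is tempered and $(2/q-1)\rho_P$ is strictly $P$-dominant. This operator plays the role of the $C$-function.

We recall two known facts. They hold with positive integers $d$ and $\ell_0$ that depend only on $G$.

\begin{enumerate}
\item[(F1)] Let $\beta$ be a reduced root and $\xi$ an irreducible representation of $M_0$. On each $K$-type, the rank one intertwining operator $\cJ_\beta(\xi,z)$ for the minimal principal series with parameter $\Lambda$ is a meromorphic function of $z=\inp{\Lambda}{\beta^\vee}$. It is holomorphic and invertible for $z\notin\frac1d\Z$. In every vertical strip, its inverse is $O(|z|^{\ell_0})$ for $|\mathrm{Im}\,z|\ge1$.
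\end{enumerate}

Indeed, the poles of $\cJ_\beta$ lie in a fixed lattice, see \cite{KS}. By \cite[Thm.\ 2.1 and \S3]{Arthur}, $\cJ_\beta=r_\beta R_\beta$, where $R_\beta$ is rational, unitary on the imaginary axis, and inverse to $R_{-\beta}$. So $R_\beta^{-1}$ is bounded at infinity. The scalar $r_\beta$ is, up to a constant, a product of at most $\dim G$ quotients $\Gamma(az+a')/\Gamma(az+a'+a'')$, with $a''\in\{\frac12,1\}$. Its zeros and poles lie in a fixed lattice. The invertibility follows from $\cJ_{-\beta}\cJ_\beta=r_{-\beta}r_\beta$, and the bound follows from Stirling's formula. Note that $\ell_0$ is independent of $\xi$ and of the $K$-type.

\begin{enumerate}
\item[(F2)] Every discrete series representation $\sigma_0$ of a group $M'$ as above embeds into a minimal principal series of $M'$ whose continuous parameter $\Lambda_0$ is real and satisfies $\inp{\Lambda_0}{\beta^\vee}\in\frac1d\Z$ for all $\beta\in\Sigma^+$.
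\end{enumerate}

The embedding is provided by Casselman's theorem \cite[Thm.\ 8.21]{CM}. Since $M'$ is linear, the infinitesimal character of $\sigma_0$ is integral. Hence $\Lambda_0$ is the restriction of an element of the weight lattice of the derived algebra of $M'$.

\begin{Defi}\label{d: regular}
An exponent $p\in(1,2)$ is \emph{regular} if
$$
(2/p-1)\inp{\rho_P}{\beta^\vee}\notin\tfrac1d\Z
$$
for every proper standard parabolic subgroup $P=MA_PN$ and every $\beta\in\Sigma(N)$. An exponent $p>2$ is regular if $p'$ is, and $p=2$ is regular.
\end{Defi}

The numbers $\inp{\rho_P}{\beta^\vee}$ form a finite set of positive rationals, and $0<2/p-1<1$. So only finitely many exponents fail to be regular, and these are rational.

\begin{Ex}
For $G=\mathrm{SL}(n,\R)$ the rank one operators are singular only at integers, and the coordinates of $\Lambda_0$ lie in $\frac12\Z$. We may therefore take $d=2$. The numbers $2\inp{\rho_P}{\beta^\vee}$ are positive integers not exceeding $2n-2$. Hence $p$ is regular unless $|2/p-1|$ is a fraction with denominator at most $2n-2$.
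\end{Ex}

\begin{Prop}\label{p: inverse}
Let $p$ be regular. After decreasing $s_0$, in a way that depends only on $G$ and $p$, the operator $\cJ_{s,\mu,\nu}$ is invertible. There is $\ell_1$, depending only on $G$, such that on each $K$-isotypic component of $\cV$,
$$
\|\partial_\nu^\gamma\cJ_{s,\mu,\nu}^{-1}\|\le C(1+|\mu|+|\nu|)^{\ell_1}\qquad(|\gamma|\le r).
$$
\end{Prop}

\begin{proof}
By (F2) and induction in stages, $\cV$ embeds into the minimal principal series of $G$ with parameter
$$
\Lambda=\Lambda_0+i\mu+(2/q-1)\rho_P+i\nu .
$$
In the compact picture the embedding does not depend on $s$, $\mu$ or $\nu$. The operator $\cJ$ is the restriction of the standard operator from $P_0$ to $(P_0\cap M)\bar N$. This is clear where both integrals converge, and it follows in general by analytic continuation in the parameter on $\fa_P$. The latter operator is a product of operators $\cJ_\beta(\xi_\beta,\inp{\Lambda}{\beta^\vee})$, one for each reduced $\beta\in\Sigma(N)$.

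By regularity and (F2), we can choose $s_0$ so that the real parts of the numbers $\inp{\Lambda}{\beta^\vee}$ stay at a fixed positive distance from $\frac1d\Z$. By (F1) and Cauchy's estimates, the product is invertible, and its inverse satisfies the required bounds. Thus $\cJ$ is injective on each isotypic component of $\cV$. These components are finite dimensional, so $\cJ$ is bijective, and $\cJ^{-1}$ is the restriction of the inverse of the product.
\end{proof}

\section{Inversion of the Harish-Chandra transform}\label{s: inversion}

Throughout this section we make the

\medskip\noindent
{\bf Assumption:} \emph{$p$ is regular, and $s_0$ is as in Proposition \ref{p: inverse}.}

\medskip
To $f\in\cK$ we associate the following functions on $L$:
$$
F_s(l)=\delta_P(l)^{1/q}f(l),\qquad F_s^+=1_{L^+}F_s.
$$
They are $K_M$-finite on both sides. By Lemma \ref{l: domination} and the estimate $\Xi_M(e^X)\le C\delta_M(X)^{-1/q_1'}$, the function $F_s^+\Xi_M$ is integrable over $L$. The contribution of the smaller faces will be measured by
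$$
\cW_s(f,I)=1+\sum_{J\supsetneq I}\int_{[0,\infty)^J}e^{-\eta|x|}S_s(f,J,x)\,dx .
$$
The constant $\eta>0$ is specified in the next proposition.

\subsection{The wall terms}\label{ss: wall}

\begin{Prop}\label{p: wall}
There are $\eta>0$ and $\ell_2\in\mathbb N$, depending only on $G$ and $p$, with the following property. For $f\in\cK$, $K_M$-finite $\xi,\xi'\in V_\sigma$ and $w\in C^r(\fa_P^*)$,
$$
\big\|\nu\mapsto w(\nu)\inp{\sigma_{\mu,\nu}(F_s^+)\xi}{\xi'}\big\|_{M_p}\le C(1+|\mu|)^{\ell_2}\,|w|_{\ell_2}\,\cW_s(f,I).
$$
\end{Prop}

\begin{proof}
First fix $u,v\in\cV$. Let $X^M$ be the component of $X$ in $\fa^M$, and extend $\nu$ by zero on $\fa^M$. By (\ref{e: Cartan}) and (\ref{e: coefficient}),
\begin{equation}\label{e: pi f}
\inp{\pi(f)u}{v}=\int_{K\times K}\int_{\fa^+}(f^{k_1,k_2})_s(X)\,e^{i\nu(X)}\int_{\bar N}W\,d\bn\,dX\,dk_1\,dk_2,
\end{equation}
where
$$
W=j(t)\,\delta_M(X)^{1/q'}\inp{\sigma_\mu(e^{X^M})u_+(k_2^{-1}\bn)}{v_-(k_1c_t\bn)}.
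$$
For fixed $x_I$, which determines $X^M$, this is a smooth function of $(t_\alpha)_{\alpha\notin I}$ on the closed unit cube. We regard its values as functions of $\nu$, with the norm
$$
\|W\|_*=\max_{|\gamma|\le r}\sup_\nu\,(1+|\mu|+|\nu|)^{-1}|\partial_\nu^\gamma W|.
$$

The dependence of $W$ on $\nu$ is through the factor $e^{i\nu(H(c_t\bn)-H(\bn))}$. Thus Lemma \ref{l: majorant} gives
$$
\|W\|_*\le B:=C\,\delta_M(X)^{1/q'-1/q_1'}\,\omega(\bn)\,(\log\langle\bn\rangle)^r .
$$
The derivative $\partial_{t_\alpha}$ acts on the polynomial $j$ and on $v_-$. On $v_-$ it acts as the left derivative along $\mathrm{Ad}(k_1)Z_\alpha$, see (\ref{e: Z}). In the compact picture, a left derivative of $v_-$ is an affine function of $(s,\mu,\nu)$ with values in a fixed finite dimensional subspace of $\cV$. Applying Lemma \ref{l: majorant} to a basis of that subspace, we find
$$
\|\partial_{t_\alpha}W\|_*\le C\langle\bn\rangle^cB\qquad(\alpha\notin I).
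$$

We now apply Lemma \ref{l: expansion} with $\Delta'=\Delta\setminus I$ and a small $\varepsilon$. The difference $1/q_1'-1/q'$ is bounded below by a positive constant, and $\rho_M$ is a combination of the roots in $I$ with positive coefficients. So $B$ decays exponentially in $|x_I|$. We obtain a decomposition $W=\sum_{J\supseteq I}W^J$, where $W^J$ depends on $X$ only through $x_J$, and
\begin{equation}\label{e: WJ}
\int_{\bar N}\|W^J\|_*\,d\bn\le Ce^{-\eta|x_J|}.
\end{equation}
Here $\eta>0$ depends only on $G$ and $p$.

Let $J\supsetneq I$, and fix $x_J$. The integral of $(f^{k_1,k_2})_s(X)e^{i\nu(X)}$ over the remaining coordinates is the Fourier transform of a measure carried by an affine subspace of $\fa_P$. By (E1), its $M_p$-norm is at most $CS_s(f,J,x_J)$. Hence, by (E4) and (\ref{e: WJ}), the product of $w$ with the contribution of $W^J$ to (\ref{e: pi f}) has $M_p$-norm at most $C(1+|\mu|)|w|_{r+1}\cW_s(f,I)$.

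The term $W^I$ is obtained by setting $t_\alpha=0$ for all $\alpha\notin I$. Then $c_t\bn=e$ and $j=j_M$. By the integration formula for $L$, its contribution to (\ref{e: pi f}) is
$$
\mathscr M(u,v)=\int_{K\times K}\int_{L^+}\delta_P(l)^{1/q}f(k_1lk_2)\inp{\sigma(l)(\cJ u)(k_2^{-1})}{v(k_1)}\,dl\,dk_1\,dk_2 .
$$
Combining this with Proposition \ref{p: multiplier}, we conclude that
\begin{equation}\label{e: main term}
\|w\,\mathscr M(u,v)\|_{M_p}\le C(1+|\mu|)\,|w|_{r+1}\,\cW_s(f,I).
\end{equation}

Finally, define $u_\xi\in\cV$ by $u_\xi(k)=\int_{K_M}\chi(km)\sigma(m)\xi\,dm$. Since $\chi*f*\chi=f$ and $L^+$ is $K_M$-invariant on both sides,
$$
\mathscr M(\cJ^{-1}u_\xi,u_{\xi'})=\inp{\sigma(F_s^+)\xi}{\xi'}.
$$
Write $\cJ^{-1}u_\xi=\sum_ia_iu_i$ in a fixed basis of the relevant isotypic components. By Proposition \ref{p: inverse},
$$
|wa_i|_{r+1}\le C(1+|\mu|)^{\ell_1}|w|_{r+1+\ell_1}.
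$$
The result follows from (\ref{e: main term}), applied to $u_i$, $u_{\xi'}$ and $wa_i$, with $\ell_2=r+1+\ell_1$.
\end{proof}

\subsection{Fourier inversion on the Levi subgroup}

\begin{Lemma}\label{l: Plancherel}
There is $\ell_3$, depending only on $G$ and $p$, with the following property. If $f\in\cK$, and $\varphi\in C_c^{\ell_3}(L)$ is $K_M$-finite on both sides, then
$$
\sup_{m\in M}\big\|Y\mapsto(F_s^+*\varphi)(me^Y)\big\|_{\CV}\le C\,\cW_s(f,I).
$$
\end{Lemma}

\begin{proof}
Harish-Chandra's inversion formula \cite{HC} reads
$$
\varphi(l)=\sum_{\text{series}}\iint\mathrm{tr}\big(\sigma_{\mu,\nu}(l^{-1})\sigma_{\mu,\nu}(\varphi)\big)\,\varpi(\mu)\,d\mu\,d\nu .
$$
The densities $\varpi$ have polynomial growth, of an order depending only on $G$. Only finitely many series contain a $K_M$-type of $\varphi$. On each series the Casimir operator of $L$ acts by a constant minus $|\mu|^2+|\nu|^2$. So, for even $\ell_3$, the matrix entries $w$ of $\sigma_{\mu,\nu}(\varphi)$ satisfy
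$$
|w|_{\ell_2}\le C(1+|\mu|)^{\ell_2-\ell_3}.
$$
For large $\ell_3$ the inversion formula therefore holds for our $\varphi$, by approximation. We choose $\ell_3$ so large that, in addition, $(1+|\mu|)^{2\ell_2-\ell_3}\varpi(\mu)$ is integrable.

Since $F_s^+\Xi_M$ is integrable, we may insert the formula into the convolution. The Fourier transform of $Y\mapsto(F_s^+*\varphi)(me^Y)$ is then
$$
\nu\mapsto\sum_{\text{series}}\int\mathrm{tr}\big(\sigma_\mu(m^{-1})\,\sigma_{\mu,\nu}(F_s^+)\,\sigma_{\mu,\nu}(\varphi)\big)\,\varpi(\mu)\,d\mu .
$$
In an orthonormal basis of $K_M$-finite vectors, the trace is a finite sum of products of matrix entries. The entries of $\sigma_\mu(m^{-1})$ are bounded by $1$ and do not depend on $\nu$. Now apply Proposition \ref{p: wall} and integrate over $\mu$.
\end{proof}

\begin{Prop}\label{p: recursion}
For every $f\in\cK$ there are a finite set $\cF\subset\cK$ and constants $C,c_1$ such that, for all $x\in[0,\infty)^I$,
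$$
S_s(f,I,x)\le C\sum_{f'\in\cF}\Big(e^{c_0|x|}\,\cW_s(f',I)+\sum_{J\supsetneq I}\ \sup_{|x'|\le|x|+c_1}S_s(f',J,x')\Big).
$$
\end{Prop}

\begin{proof}
As the translates of $f$ span a finite dimensional subspace of $\cK$, it suffices to estimate $\|f_s(x,\,\cdot\,)\|_{\CV}$. Let $X\in\fa^M$ have coordinates $x_I=x$, and put $m=e^X$. Then
\begin{equation}\label{e: f and F}
f_s(X+Y)=\delta_M(X)^{1/q}F_s^+(me^Y)\qquad(Y\in\fa_P).
\end{equation}
By (\ref{e: parametrix}) on $L$, with $\ell=\ell_3$, we have a finite sum
$$
F_s=\sum_ia_i(s)\,F_{i,s}*\varphi_i .
$$
Here the $F_{i,s}$ are associated with fixed right derivatives $f_i\in\cK$ of $f$, the $a_i(s)$ are bounded, and $\varphi_i\in C_c^{\ell_3}(L)$. The functions $F_s$ and $F_{i,s}$ have only finitely many right $K_M$-types. Projecting the $\varphi_i$ onto these types, we may assume that they are $K_M$-finite on both sides.

Let $X_L(l)$ be the Cartan projection of $l\in L$, taken with coordinates $x_I\ge0$. The set
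$$
Q(l)=\{Y\in\fa_P:le^Y\in L^+\}=\{Y\in\fa_P:\alpha(Y)\ge-\alpha(X_L(l))\text{ for }\alpha\notin I\}
$$
is an orthant. Let $l'$ be either $m$ or an element $ml^{-1}$ with $l\in\bigcup_i\mathrm{supp}\,\varphi_i$. Then $X_L(l')-X$ is bounded, uniformly in $x$. So there is an orthant $Q'$ contained in all these $Q(l')$, whose corner is at bounded distance from their corners.

Let $f'$ be $f$ or one of the $f_i$, with associated function $F_s'$. We claim that
\begin{equation}\label{e: corner}
\big\|Y\mapsto F_s'(l'e^Y)\big(1_{Q(l')}-1_{Q'}\big)(Y)\big\|_{\CV}\le C\delta_M(X)^{-1/q}\sum_{J\supsetneq I}\ \sup_{|x'|\le|x|+c_1}S_s(f',J,x').
\end{equation}
Indeed, write $l'=k_1e^{X'}k_2$, with $X'=X_L(l')$ and $k_i\in K_M$. Since $K_M$ centralizes $\fa_P$, for $Y\in Q(l')$ we have
$$
F_s'(l'e^Y)=\delta_M(X')^{-1/q}(f'^{\,k_1,k_2})_s(X'+Y).
$$
In the coordinates $y_\alpha=\alpha(X'+Y)$, $\alpha\notin I$, the set $Q(l')$ is given by $y_\alpha\ge0$. The set $Q'$ is given by $y_\alpha\ge a_\alpha$, with bounded $a_\alpha\ge0$. By inclusion and exclusion, $1_{Q(l')}-1_{Q'}$ is a signed sum, over $J\supsetneq I$, of the indicator functions of the sets
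$$
\{Y\in Q(l'):y_\alpha<a_\alpha\text{ for all }\alpha\in J\setminus I\}.
$$
Integrating over these bounded coordinates and using (E1), we obtain (\ref{e: corner}).

Write $\equiv$ for equality up to functions of $Y$ whose norm is bounded by the sum over $f'$ of the right-hand sides of (\ref{e: corner}). Then
\begin{align*}
F_s^+(me^Y)\equiv F_s(me^Y)1_{Q'}(Y)&=\sum_ia_i(s)\int_L\varphi_i(l)\,F_{i,s}(ml^{-1}e^Y)\,1_{Q'}(Y)\,dl\\
&\equiv\sum_ia_i(s)\,(F_{i,s}^+*\varphi_i)(me^Y).
\end{align*}
The proposition follows from (\ref{e: f and F}), Lemma \ref{l: Plancherel} and the inequality $\delta_M(X)^{1/q}\le e^{c_0|x|}$.
\end{proof}

\subsection{Growth of the slices}

\begin{Thm}\label{t: growth}
Let $p\in(1,2)$ be regular. For every $f\in\cK$ and $\varepsilon>0$,
$$
\sup_{J,x}S_s(f,J,x)\le Cs^{-\varepsilon}\qquad(0<s\le s_0).
$$
\end{Thm}

\begin{proof}
By (\ref{e: uniform}), it suffices to show that $\theta_\emptyset=0$. Choose $\kappa\in(0,1)$ with $\kappa c_0<\eta$. This choice does not depend on the kernel.

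Let $I\subsetneq\Delta$, and put $\theta^*=\max_{J\supsetneq I}\theta_J$. For $J\supsetneq I$ and $f\in\cK$, the slice $S_s(f,J,x)$ is bounded both by $Cs^{-\theta_\emptyset-\varepsilon}$ and by $Cs^{-\theta^*-\varepsilon}e^{c_0|x|}$. A geometric mean gives
$$
S_s(f,J,x)\le Cs^{-(1-\kappa)\theta_\emptyset-\kappa\theta^*-\varepsilon}e^{\kappa c_0|x|}.
$$
Since $\kappa c_0<\eta$, it follows that $\cW_s(f,I)\le Cs^{-(1-\kappa)\theta_\emptyset-\kappa\theta^*-\varepsilon}$. The second term in Proposition \ref{p: recursion} is at most $Cs^{-\theta^*-\varepsilon}e^{c_0|x|}$, and $\theta^*\le\theta_\emptyset$. That proposition therefore yields $\theta_I\le(1-\kappa)\theta_\emptyset+\kappa\theta^*$, or
$$
\theta_\emptyset-\theta_I\ge\kappa\min_{J\supsetneq I}(\theta_\emptyset-\theta_J).
$$
All these numbers are finite, and $\theta_\Delta=0$. By downward induction on $I$ we find $\theta_\emptyset-\theta_I\ge\kappa^{r-|I|}\theta_\emptyset$. For $I=\emptyset$ this says that $\kappa^r\theta_\emptyset\le0$.
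\end{proof}

\section{Approximation of convolution operators}\label{s: approximation}

\subsection{Comparison of two dampings}

In this subsection $p\in(1,2)$ need not be regular. Let $f\in\cK$. For $y\in\R$, let $\mathsf m_y$ be multiplication by $e^{iyb}$ on $L^p(G)$, and put
$$
T_{f,s}=\frac1\pi\int_\R\mathsf m_yT_f\,\mathsf m_{-y}\,\frac{s\,dy}{s^2+y^2}.
$$
Then $\|T_{f,s}\|\le\|T_f\|$, and $T_{f,s}\to T_f$ strongly as $s\downarrow0$. The kernel of $T_{f,s}$ is
$$
(g_1,g_2)\mapsto f(g_1g_2^{-1})\,e^{-s|b(g_1)-b(g_2)|}.
$$

\begin{Prop}\label{p: comparison}
Let $f\in\cK$ and $\psi\in C_c^\infty(G)$. For $0<s\le s_0$ there is an operator $B_s$ in the norm closure of $\lambda(C_c^\infty(G))$ such that
$$
\|\lambda(\psi)T_{f,s}\lambda(\psi)-B_s\|\le Cs\Big(1+\sup_{J,x}S_s(f,J,x)\Big).
$$
\end{Prop}

\begin{proof}
Let $u_0,v_0\in C_c(G)$ with $\|u_0\|_p=\|v_0\|_{p'}=1$. Put $u=\psi*u_0$ and $v=\check\psi*v_0$, where $\check\psi(g)=\psi(g^{-1})$. In this proof the pairings are bilinear.

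Let $E=L^p(P_0)$, taken with respect to right Haar measure. For $g\in G$ we define $U(g)\in E$ and $V(g)\in E^*$ by $U(g)(y)=u(gy)$ and $V(g)(y)=v(gy)$. If $g\in ke^{H(g)}N_0$, then $\|U(g)\|=e^{-b(g)/p}\|U(k)\|$. The same holds for the function $U_0$ associated with $u_0$, and $\int_K\|U_0(k)\|^p\,dk=1$. Since $U(k)=\int_G\psi(kg^{-1})U_0(g)\,dg$, the norm $\|U(k)\|$ is bounded on $K$. The same argument applies to $v$ and its left derivatives. Using (\ref{e: Z}), we obtain
\begin{equation}\label{e: UV}
\|U(k\bn)\|\le Ce^{-b(\bn)/p},\qquad\|V(k\bn)\|\le C,\qquad\|\partial_{t_\alpha}V(kc_t\bn)\|\le C\langle\bn\rangle^c
\end{equation}
for $k\in K$ and $\bn\in\bar N_0$. The constants do not depend on $u_0$ or $v_0$.

The formula $(\tau(X)\phi)(y)=e^{-2\rho(X)/p}\phi(e^{-X}y)$ defines an isometric representation $\tau$ of $\fa$ on $E$. It is the translation representation on functions with values in $L^p(M_0N_0)$.

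Let $g=k_1e^Xk_2$ with $X\in\fa^+$, and let $\Phi$ be a bounded continuous function on $\R$. We substitute $z=k_1(c_t\bn)y$, with $\bn\in\bar N_0$ and $y\in P_0$. Then $g^{-1}z=k_2^{-1}\bn e^{-X}y$, and we find
\begin{multline}\label{e: regular coefficient}
\int_Gu(g^{-1}z)v(z)\,\Phi\big(b(z)-b(g^{-1}z)\big)\,dz\\
=\delta(X)^{-1/p'}\int_{\bar N_0}\Phi\big(2\rho(X)-b_t(\bn)\big)\inp{\tau(X)U(k_2^{-1}\bn)}{V(k_1c_t\bn)}\,d\bn .
\end{multline}
Taking $\Phi=1$, we see from (\ref{e: UV}) and (\ref{e: moment}) that $|\inp{\lambda(g)u}{v}|\le C\delta(g)^{-1/p'}$. By Lemma \ref{l: domination}, the formula
$$
\inp{B_su_0}{v_0}=\int_Gf(g)\delta(g)^{-s}\inp{\lambda(g)u}{v}\,dg
$$
defines a bounded operator $B_s$. Truncating the integral shows that $B_s$ is a norm limit of elements of $\lambda(C_c^\infty(G))$.

By (\ref{e: Cartan}) and (\ref{e: regular coefficient}), the difference $\inp{T_{f,s}u}{v}-\inp{B_su_0}{v_0}$ is the integral over $K\times K$ of
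\begin{equation}\label{e: difference}
\int_{\bar N_0}\int_{\fa^+}f(k_1e^Xk_2)\,\delta(X)^{1/p}j(t)\,\Psi\,\inp{\tau(X)U(k_2^{-1}\bn)}{V(k_1c_t\bn)}\,dX\,d\bn,
\end{equation}
where $\Psi=e^{-s|2\rho(X)-b_t(\bn)|}-\delta(X)^{-s}$. We write
$$
\Psi=\delta(X)^{-s}\big(e^{sb_t(\bn)}-1\big)+\Psi_0 .
$$
By (\ref{e: bt}), the term $\Psi_0$ vanishes unless $2\rho(X)\le b(\bn)$, and $|\Psi_0|\le2sb(\bn)e^{s_0b(\bn)}$. Its contribution to (\ref{e: difference}) is therefore at most
$$
Cs\int_{\bar N_0}b^{r+1}e^{-(1/p-s_0)b}\,d\bn .
$$
This integral is finite, since $1/p-s_0>1/2$.

The remaining part of (\ref{e: difference}) is
$$
\int_{\bar N_0}\int_{\fa^+}(f^{k_1,k_2})_s(X)\inp{\tau(X)U(k_2^{-1}\bn)}{W}\,dX\,d\bn,\qquad W=j(t)\big(e^{sb_t(\bn)}-1\big)V(k_1c_t\bn).
$$
The first order left derivatives of $b$ are bounded, so $|\partial_{t_\alpha}b_t(\bn)|\le C\langle\bn\rangle^c$. Together with (\ref{e: UV}), this shows that Lemma \ref{l: expansion} applies to $W$, with $\Delta'=\Delta$, $B=Cs(1+b(\bn))e^{s_0b(\bn)}$ and $R=C\langle\bn\rangle^c$.

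In the term $W_J$ we first integrate over the coordinates outside $J$, on which $W_J$ does not depend. By (E1), the resulting operator on $E$ has norm at most $S_s(f,J,x_J)$. The contribution of $W_J$ is thus at most
$$
Cs\int_{\bar N_0}(1+b)e^{-(1/p-s_0)b}\langle\bn\rangle^{c\varepsilon}\,d\bn\ \int_{[0,\infty)^J}e^{-\varepsilon|x|/r}S_s(f,J,x)\,dx .
$$
For small $\varepsilon$ the first integral is finite, by (\ref{e: moment}). This completes the proof.
\end{proof}

\subsection{Pseudomeasures}\label{ss: main}

We now allow any $p\in(1,\infty)$.

\begin{Thm}\label{t: main}
Let $G$ be the group of real points of a connected semisimple algebraic group over $\R$, and let $p$ be regular for $G$. Then every $T\in\CV_p(G)$ is the strong limit of a sequence $\lambda(\varphi_n)$, with $\varphi_n\in C_c^\infty(G)$ and $\|\lambda(\varphi_n)\|\le\|T\|$. In particular,
$$
\CV_p(G)=\PM_p(G).
$$
This holds for all $p$ outside a finite set of rational numbers depending on $G$.
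\end{Thm}

\begin{proof}
For $p=2$ this is the commutation theorem combined with Kaplansky's density theorem. Let $p<2$ and $\|T\|=1$. Let $\mathscr B$ be the right-hand side of (\ref{e: Kaplansky}).

Choose $\varphi\in C_c^\infty(G)$ non-negative, of integral $1$ and $K$-finite on both sides. Then $f=\varphi*T\varphi$ belongs to $\cK$, and $\|T_f\|\le1$. By Proposition \ref{p: comparison} and Theorem \ref{t: growth},
$$
\|\lambda(\varphi)T_{f,s}\lambda(\varphi)-B_s\|\le Cs^{1/2}.
$$
Hence $\limsup_{s\downarrow0}\|B_s\|\le1$, and $B_s$ converges strongly to $\lambda(\varphi)T_f\lambda(\varphi)$. It follows that
$$
\lambda(\varphi)^2\,T\,\lambda(\varphi)^2\in\mathscr B.
$$

There is a sequence of such functions $\varphi$ for which $\lambda(\varphi)$ converges strongly to the identity. To obtain one, convolve a non-negative smooth approximate identity of $G$ on both sides with a non-negative $K$-finite approximate identity of $K$. We conclude that $T\in\mathscr B$. The strong topology is metrizable on bounded sets, so $T$ is the limit of a sequence.

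If $p>2$, we apply the result for $p'$ to $T^*$ and take adjoints. This gives approximation in the weak operator topology. The approximating set is convex, so its weak and strong closures agree.

Finally, a bounded strongly convergent sequence converges weak$^*$. Hence $T\in\PM_p(G)$. The last assertion was noted after Definition \ref{d: regular}.
\end{proof}

\begin{Cor}
Let $H$ be a connected linear semisimple Lie group. For all $p$ outside a finite set of rational numbers, $\CV_p(H)=\PM_p(H)=A_p(H)^*$.
\end{Cor}

\begin{proof}
The group $H$ is an open subgroup of a group $G$ as in the theorem. An operator $T\in\CV_p(H)$ extends to an element of $\CV_p(G)$ of the same norm, by letting it act on each coset $Hg$. Approximate this extension by operators $\lambda(\varphi_n)$. Their compressions to $L^p(H)$ are the convolutions by $\varphi_n|_H$, and they converge strongly to $T$. The identification of $\PM_p(H)$ with $A_p(H)^*$ holds for every locally compact group, see \cite[\S2]{DS}.
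\end{proof}

\begin{Rem}
By \cite[Thm.\ 1.5]{Vergara}, a connected simple Lie group with finite center and real rank at least two fails the $p$-approximation property for every $p$. The corollary therefore shows that this property is not necessary for (\ref{e: Herz}), for any irrational $p$.
\end{Rem}

\begin{Rem}\label{r: singular}
Regularity enters only through Proposition \ref{p: inverse}. At a non-regular exponent, $\cJ_{s,\mu,\nu}^{-1}$ may grow like a negative power of $s$, which can offset the factor $s$ in Proposition \ref{p: comparison}. Our argument does not decide whether (\ref{e: Herz}) holds for every $G$ at these exponents.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{Anker} J.-Ph. Anker, $L_p$ Fourier multipliers on Riemannian symmetric spaces of the noncompact type, \emph{Ann. of Math.} 132 (1990), 597--628.
\bibitem{Arthur} J. Arthur, Intertwining operators and residues I. Weighted characters, \emph{J. Funct. Anal.} 84 (1989), 19--84.
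\bibitem{BK} E. P. van den Ban and J. J. Kuit, Cusp forms for reductive symmetric spaces of split rank one, \emph{Represent. Theory} 21 (2017), 467--533.
\bibitem{CM} W. Casselman and D. Mili\v ci\'c, Asymptotic behavior of matrix coefficients of admissible representations, \emph{Duke Math. J.} 49 (1982), 869--930.
\bibitem{Cowling1} M. Cowling, La synth\`ese des convoluteurs de $L^p$ de certains groupes pas moyennables, \emph{Boll. Un. Mat. Ital. A} (5) 14 (1977), 551--555.
\bibitem{Cowling2} M. Cowling, The predual of the space of convolutors on a locally compact group, \emph{Bull. Austral. Math. Soc.} 57 (1998), 409--414.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988), 97--110.
\bibitem{DS} M. Daws and N. Spronk, On convoluters on $L^p$-spaces, \emph{Studia Math.} 245 (2019), 15--31; arXiv:1308.1073.
\bibitem{DL} M. Duflo and J.-P. Labesse, Sur la formule des traces de Selberg, \emph{Ann. Sci. \'Ecole Norm. Sup.} 4 (1971), 193--284.
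\bibitem{HL} U. Haagerup and T. de Laat, Simple Lie groups without the approximation property, \emph{Duke Math. J.} 162 (2013), 925--964.
\bibitem{HC} Harish-Chandra, Harmonic analysis on real reductive groups III, \emph{Ann. of Math.} 104 (1976), 117--201.
\bibitem{Helgason} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.
\bibitem{Herz1} C. Herz, Sur le ph\'enom\`ene de Kunze--Stein, \emph{C. R. Acad. Sci. Paris} 271 (1970), A491--A493.
\bibitem{Herz2} C. Herz, Harmonic synthesis for subgroups, \emph{Ann. Inst. Fourier} 23 (1973), 91--123.
\bibitem{Ionescu} A. D. Ionescu, Singular integrals on symmetric spaces, II, \emph{Trans. Amer. Math. Soc.} 355 (2003), 3359--3378.
\bibitem{KS} A. W. Knapp and E. M. Stein, Intertwining operators for semisimple groups, \emph{Ann. of Math.} 93 (1971), 489--578; II, \emph{Invent. Math.} 60 (1980), 9--84.
\bibitem{LS} V. Lafforgue and M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011), 71--116.
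\bibitem{deLeeuw} K. de Leeuw, On $L_p$ multipliers, \emph{Ann. of Math.} 81 (1965), 364--379.
\bibitem{Vergara} I. Vergara, The $p$-approximation property for simple Lie groups with finite center, \emph{J. Funct. Anal.} 273 (2017), 3463--3503; arXiv:1609.07632.
\end{thebibliography}

\end{document}
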